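# HYPOELLIPTICITY WITHOUT DISSIPATION IN INFINITE DIMENSIONS AND AN APPLICATION TO THE INVERSE CASCADE

Claude

*Autonomous unpublished manuscript*

We prove a long-time theorem of Hörmander type for conservative stochastic evolution equations with a group generator and a quadratic drift. Time averages are microcanonical in the directions of the Lie brackets, and they do not charge the unstable states where the brackets degenerate. We apply this to the untruncated two-dimensional Euler equation with a noise of arbitrarily small amplitude that changes only the Fourier phases, and obtain Kraichnan's dual cascade. For almost every initial condition, all the energy goes to the largest scale and the remaining enstrophy goes to infinitely small scales. In three dimensions the energy goes to infinitely small scales.

**1. Introduction.** Let $A$ generate a unitary group on a Hilbert space $H$. We study the behavior as $t\to\infty$ of equations

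$$dz_t=(Az_t+X(z_t))\,dt+\sum_i\sigma_i(z_t)\circ dB^i_t \tag{E}$$

whose vector fields are divergence-free and preserve the norm. For a group generator and smoothing vector fields, Baudoin and Teichmann [2] showed that Hörmander's bracket condition gives densities to the finite-dimensional projections of the solution at a fixed time. A parabolic version is in [10].

In finite dimensions the bracket condition gives much more. If it holds on a compact connected level set of the conserved quantities, then time averages converge to the microcanonical measure. Hairer and Mattingly [11, 12] developed an infinite-dimensional ergodic theory based on brackets, but it needs dissipation of the high modes. For (E) there is no dissipation and no volume measure. Moreover, a solution can converge weakly to precisely those states at which the bracket condition fails.

Our main example is the Euler equation for the vorticity $\omega=\operatorname{curl}u$ on $\mathbb T^2=(\mathbb R/2\pi\mathbb Z)^2$, with random phases:

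$$d\omega_k=-(u\cdot\nabla\omega)_k\,dt+i\,\omega_k\circ d(m_k\cdot B_t),\qquad k\in\mathbb Z^2\setminus\{0\}. \tag{1.1}$$

The noise preserves every $|\omega_k|$, so all transfer between scales is due to the Euler nonlinearity. The energy $\mathcal E=\sum|k|^{-2}|\omega_k|^2$ and the enstrophy $\mathcal Z=\sum|\omega_k|^2$ are conserved. From these two conservation laws and the equilibria of truncated systems, Kraichnan [15] predicted that enstrophy moves to small scales while energy accumulates at the largest scale. We write $\langle f\rangle_T=T^{-1}\int_0^Tf(z_t)\,dt$ and formulate the prediction as follows.

CRITERION 1. Let $\Pi$ be the projection onto the modes with $|k|=1$. A solution *condenses* if

$$\lim_{T\to\infty}\big\langle\|u-\Pi u\|_{L^2}^2\big\rangle_T=0 .$$

REMARK 1. Condensation contains both halves of the dual cascade. Energy and enstrophy agree on the range of $\Pi$. Hence, for every $n\ge1$, the enstrophy of the modes $|k|>n$ tends to $\mathcal Z-\mathcal E$ along a set of times of density one.

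We prove that *for almost every initial condition the solution of* (1.1) *condenses almost surely* (Theorem 2). Two Brownian motions suffice, for instance with

$$m_k=\varepsilon\big((k_1+ik_2)^3+\tfrac12\sin(k_1+\sqrt2\,k_2)\big)\in\mathbb C=\mathbb R^2 \tag{1.2}$$

and any $\varepsilon>0$. "Almost every" refers to Gaussian measures of arbitrary amplitude and arbitrarily high Sobolev regularity. It cannot be replaced by "every," since a plane wave remains a plane wave. In three dimensions we prove the opposite behavior, in agreement with [16]: the energy leaves every bounded set of wave numbers.

We are not aware of an earlier proof of condensation for a model that has the full Euler nonlinearity and neither truncation nor dissipation. Dual flux laws for the Navier–Stokes equation are derived in [4] under a hypothesis of anomalous dissipation. For Galerkin models, ergodicity under random splitting is proved in [1], and condensation bounds under forcing, damping and random stirring are obtained in [20]. Unbounded Sobolev norms for a random Schrödinger equation are found in [17]. The use of a conservative noise in place of the ergodic hypothesis goes back to [18], and noise on the phases is used in wave turbulence in [19].

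The noise in (1.1) is strong at high frequencies and does not preserve the higher Casimirs. We make no claim about the deterministic Euler equation, and we obtain no rate of convergence.

The proof draws on several known ideas. Sublinear growth of entropy implies asymptotic invariance, as for random walks on groups [13]. Rough phases turn the equation into a Young equation [6, 7]. Modified energies control the transport of Gaussian measures [21]. The central step, Lemma 1, shows that no mass can remain on an unstable steady state. It plays the role that Furstenberg's criterion [9], or its hypoelliptic version [3], plays in finite dimensions. We prove it by a spectral radius argument on the free group, in the spirit of Kesten [14], which does not depend on the dimension.

Section 2 contains the general theorem. In Section 3 we verify its hypotheses for the Euler equations.

**2. Brackets and entropy in Hilbert spaces.** Let $\mathcal A$ be a countably infinite set of *modes* and regard $H=\ell^2(\mathcal A;\mathbb C)$ as a real Hilbert space. Let $B=(B^i)_{i\in I}$ be a finite or countable family of independent Brownian motions. Each mode carries real numbers $\lambda_a,\Omega_a$ and a vector $m_a\in\ell^2(I)$. We also use signed modes, with

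$$z_{-a}=\bar z_a,\qquad\lambda_{-a}=\lambda_a,\qquad\Omega_{-a}=-\Omega_a,\qquad m_{-a}=-m_a .$$

We are given a family of *triads* $\tau=(a,b,c)$. These are triples of signed modes with three different underlying modes, no two of which differ only by a permutation and an overall sign. Each has a coupling constant $g_\tau\in\mathbb C\setminus\{0\}$. For $\zeta\in\mathbb C$, let $Y_\tau^\zeta$ be the vector field

$$\dot z_a=\zeta g_\tau(\lambda_b-\lambda_c)\bar z_b\bar z_c\qquad\text{and cyclically in }(a,b,c),$$

with all other components zero. It is divergence-free and preserves $\|z\|^2$ and $\sum\lambda_a|z_a|^2$. We consider (E) with

$$(Az)_a=i\Omega_az_a,\qquad X=\sum_\tau Y^1_\tau,\qquad\sigma_j(z)_a=i\,m^j_az_a .$$

Put

$$m_\tau=m_a+m_b+m_c,\qquad\Omega_\tau=\Omega_a+\Omega_b+\Omega_c,\qquad\Gamma_\tau=|m_\tau|^2,\qquad c_\tau=|g_\tau|\max_{e,e'\in\tau}|\lambda_e-\lambda_{e'}|.$$

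A bracket with $\sigma_j$ multiplies each $g_\tau$ by $\pm im^j_\tau$. Thus the $Y^\zeta_\tau$ are the components into which iterated Lie brackets resolve the drift.

Fix finite sets $\mathcal A_N\uparrow\mathcal A$, with corresponding subspaces $H_N$ and projections $P_N$. The Galerkin system keeps the triads inside $\mathcal A_N$ and starts from $P_Nz_0$. Its flow $\Phi^N_t$ preserves the norm and Lebesgue measure on $H_N$. We write $\operatorname{Ent}(f)=-\int f\log f$ and assume the following.

- **(H1)** The vectors $m_a$, $a\in\mathcal A$, are linearly independent over $\mathbb Q$.
- **(H2)** There are numbers $\varrho_\tau\ge1$, with $\sum_\tau\varrho_\tau^{-p}<\infty$ for some $p$, such that
$$\sum_\tau c_\tau\varrho_\tau(1+\Gamma_\tau)^{-2/5}|z_az_bz_c|\le C\|z\|^3 .$$
- **(H3)** The initial condition is independent of $B$, satisfies $\|z_0\|\le M$, and each $P_Nz_0$ has a bounded density. For some $\delta>0$, the densities $f^N_t$ of the Galerkin solutions satisfy
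$$\sup_N\big(\operatorname{Ent}(f^N_T)-\operatorname{Ent}(f^N_0)\big)=O(T^{1-\delta})\qquad(T\to\infty).$$

To construct solutions, put $\theta_a(t)=\Omega_at+m_a\cdot B_t$ and $z_a=e^{i\theta_a}v_a$. With $\theta_\tau=\theta_a+\theta_b+\theta_c$, equation (E) becomes

$$dv_t=d\mathbf X_t(v_t),\qquad\mathbf X_t=\sum_\tau Y_\tau^{I_\tau(t)},\qquad I_\tau(t)=\int_0^te^{-i\theta_\tau(r)}\,dr. \tag{2.1}$$

Fix $t_0>0$. We denote by $[\,\cdot\,]$ the Hölder norm of exponent $11/20$ on $[0,t_0]$, both for scalar paths and for paths in the Banach space of bounded quadratic maps of $H$.

We use the following standard facts on Young equations (see [8], Chapter 8). Suppose that $[\mathbf X]<\infty$ and that $\mathbf X_t(v)$ is orthogonal to $v$ for all $t,v$. Then (2.1) has a unique solution, and its norm is constant. The solution map $\Psi_t$ is a diffeomorphism. Both $\Psi_t$ and $D\Psi_t$ depend continuously on $\mathbf X$, uniformly on balls and in $t\le t_0$. Since the norm is conserved, a cutoff reduces these statements to the usual ones for bounded vector fields.

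PROPOSITION 1. *Assume* (H1) *and* (H2).

(i) *Almost surely the series in* (2.1) *converges in the norm $[\,\cdot\,]$. Hence* (E) *has a unique global solution in the sense of* (2.1), *and it is the limit in $C([0,t_0];H)$ of the Galerkin solutions.*

(ii) *Let $\tau_0$ be a triad, let $|\zeta|\in\{0,1\}$ and $\varepsilon>0$, and prescribe target phases for finitely many modes. With positive probability, $[\mathbf X_t-tY^\zeta_{\tau_0}]<\varepsilon$ and the phases $\theta_a(t_0)$ of these modes are within $\varepsilon$ of their targets modulo $2\pi$.*

PROOF. (i) We allow $B$ to be shifted by a deterministic Cameron–Martin path. The constants below do not depend on the shift. For $r'\le r$ we have

$$\big|\mathbb E(e^{-i\theta_\tau(r)}\mid\mathcal F_{r'})\big|=e^{-\Gamma_\tau(r-r')/2}.$$

So the conditional mean of $I_\tau(t)-I_\tau(s)$ given $\mathcal F_s$ has modulus at most $\min(t-s,2/\Gamma_\tau)$. The integrand in the Clark–Ocone formula for this increment has modulus at most $2\Gamma_\tau^{-1/2}$. For every finite $p$ it follows that

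$$\|I_\tau(t)-I_\tau(s)\|_{L^p}\le C\min\big(t-s,\sqrt{(t-s)/\Gamma_\tau}\big)\le C(t-s)^{3/5}(1+\Gamma_\tau)^{-2/5}.$$

By Kolmogorov's criterion, each moment of $(1+\Gamma_\tau)^{2/5}[I_\tau]$ is bounded uniformly in $\tau$. By (H2) and polarization, for every finite set $\mathcal T$ of triads,

$$\Big[\sum_{\tau\notin\mathcal T}Y_\tau^{I_\tau}\Big]^p\le C\sum_{\tau\notin\mathcal T}\varrho_\tau^{-p}\big((1+\Gamma_\tau)^{2/5}[I_\tau]\big)^p. \tag{2.2}$$

The right-hand side has expectation at most $C\sum_{\tau\notin\mathcal T}\varrho_\tau^{-p}$. This proves (i).

(ii) For small $\varepsilon'>0$, consider the event that $\sup_{t\le t_0}|m_{\tau_0}\cdot B_t|<\varepsilon'$ and $|m_a\cdot B_{t_0}|<\varepsilon'$ for the prescribed modes. It has some probability $p_0>0$. By (2.2) we can choose a finite $\mathcal T\ni\tau_0$ such that, for every shift, the sum over $\tau\notin\mathcal T$ has norm below $\varepsilon/2$ with probability at least $1-p_0/2$.

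Consider the torus of phases $\vartheta$ of the prescribed modes and of the modes occurring in $\mathcal T$. Take the uniform measure on $\{e^{-i\vartheta_{\tau_0}}=\zeta\}$ if $|\zeta|=1$, and on the whole torus if $\zeta=0$. Then $e^{-i\vartheta_{\tau_0}}$ has mean $\zeta$. For the other $\tau\in\mathcal T$, the character $e^{-i\vartheta_\tau}$ has mean zero, because it is not a power of the character of $\tau_0$.

Let $\vartheta(t)$ be a measurable 1-periodic function with this distribution. By (H1) and Kronecker's theorem, the points $(m_a\cdot y)_a$, $y\in\ell^2(I)$, are dense in the torus. Hence there are smooth paths $y_n$ with $y_n(0)=0$ such that, modulo $2\pi$, the phases $\Omega_at+m_a\cdot y_n(t)$ are within $1/n$ of $\vartheta_a(nt)$ outside a set of times of measure $1/n$, and within $1/n$ of the targets at $t=t_0$.

Replace $B$ by $B+y_n$. For almost every path, $I_{\tau_0}(t)\to\zeta\int_0^te^{-im_{\tau_0}\cdot B_r}dr$, and $I_\tau\to0$ for the other $\tau\in\mathcal T$. These functions are 1-Lipschitz, so the convergence holds in $[\,\cdot\,]$. For small $\varepsilon'$ and large $n$, the path $B+y_n$ therefore has the required properties with probability at least $p_0/4$. The Cameron–Martin theorem concludes the proof. □

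REMARK 2. The Galerkin system is driven by $P_N\mathbf X_t(P_N\,\cdot\,)$. Once $\mathcal A_N$ contains $\tau_0$, this driver is at least as close to $tY^\zeta_{\tau_0}$ as $\mathbf X$ is. A single event of positive probability thus serves for all large $N$.

Call a triad *nondegenerate* if its three values of $\lambda$ are different. After reordering, which changes at most the sign of $g_\tau$, we have $\lambda_a<\lambda_b<\lambda_c$. Put

$$\beta_a=\frac{\lambda_c-\lambda_b}{\lambda_c-\lambda_a},\qquad\beta_c=\frac{\lambda_b-\lambda_a}{\lambda_c-\lambda_a},\qquad J_a=|z_a|^2+\beta_a|z_b|^2,\qquad J_c=|z_c|^2+\beta_c|z_b|^2 .$$

The fields $Y^\zeta_\tau$ preserve $J_a$ and $J_c$. Given these two quantities, $x=|z_b|^2$ ranges over $[0,x_*]$, where $x_*=\min(J_a/\beta_a,J_c/\beta_c)$.

The *microcanonical average* $\mathsf M_\tau\psi(z)$ is the mean of $\psi$ when $x$ is uniform on $[0,x_*]$, the three phases are independent and uniform, and $J_a,J_c$ and all other modes are kept fixed. Let $\mathbb B$ be the ball $\{\|z\|\le M\}$ with the weak topology. It is compact and metrizable, and $\mathsf M_\tau$ maps $C(\mathbb B)$ into itself.

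All the fields $Y^\zeta_\tau$ vanish on

$$\Sigma_\tau=\{z_a=z_c=0,\ z_b\ne0\},$$

although $x_*>0$ there. Invariance under the brackets therefore cannot rule out mass on $\Sigma_\tau$. We need a stronger property.

A sequence of bounded probability densities $q_n$ on $H_{N_n}\cap\mathbb B$, with $N_n\to\infty$, is called *asymptotically invariant* if

$$\mathbb E\,\|q_n\circ\Phi^{N_n}_{t_0}-q_n\|_{L^1}\to0\qquad\text{for every }t_0>0. \tag{2.3}$$

In any fixed event of positive probability we can then select, for each $n$, a Brownian path such that the norm in (2.3) tends to zero along the selected paths.

LEMMA 1. *Assume* (H1) *and* (H2). *Let $\nu$ be a weak limit on $\mathbb B$ of an asymptotically invariant sequence. Then $\nu(\Sigma_\tau)=0$ for every nondegenerate triad $\tau$.*

PROOF. Suppose that $\nu(\Sigma_\tau)>0$. Choose $z_*\ne0$ in the support of the distribution of $z_b$ under $\nu|_{\Sigma_\tau}$.

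*Four cones.* Write $z=(\xi,y)$, where

$$\xi=\big(z_a/\sqrt{\lambda_c-\lambda_b},\ \bar z_c/\sqrt{\lambda_b-\lambda_a}\big)\in\mathbb C^2$$

and $y$ collects the other modes, including $z_b$. We use the equivalent norm $|z|^2=|\xi|^2+\|y\|^2$. At a point with $\xi=0$ and $z_b=z_*$, the linearization of $Y^\zeta_\tau$ is

$$\dot\xi=\begin{pmatrix}0&\zeta w\\ \overline{\zeta w}&0\end{pmatrix}\xi,\qquad\dot y=0,\qquad w=-g_\tau\bar z_*\sqrt{(\lambda_c-\lambda_b)(\lambda_b-\lambda_a)}\ne0 .$$

Choose $t_0$ with $e^{|w|t_0}=100$. Let $G_1,G_2$ be the time-$t_0$ maps of $Y^1_\tau,Y^i_\tau$, and put $G_{-j}=G_j^{-1}$. For $j=\pm1,\pm2$, the linearization $D_j$ of $G_j$ multiplies a complex line $E_j\subset\mathbb C^2$ by $100$. It multiplies the orthogonal line $E_{-j}$ by $1/100$ and fixes $y$. If $l\ne-j$, the projection onto $E_j$ of a unit vector of $E_l$ has length at least $1/\sqrt2$. Define

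$$\mathcal C_j=\{v:\operatorname{dist}(v,E_j)\le|v|/4\}.$$

For $v\in\mathcal C_l$ and $l\ne-j$, the projection of $v$ onto $E_j$ has length at least $\frac25|v|$.

*Two maps.* Consider the convex set

$$U=\{z\in H_{N_n}\cap\mathbb B:\ |\xi|<r,\ |z_b-z_*|<r\}.$$

The derivative $DG_j$ depends only on the three modes of $\tau$. We can therefore fix $r<|z_*|$, independent of $n$, such that $\|DG_j-D_j\|\le1/2$ on $U$.

Apply Proposition 1(ii) with $\zeta=1$ and with $\zeta=i$, taking target phase zero for $a,b,c$. By Remark 2 and (2.3) we obtain, for large $n$, two realizations $F_1,F_2$ of $\Phi_{t_0}^{N_n}$ with

$$\|q_n\circ F_j-q_n\|_{L^1}\to0. \tag{2.4}$$

On the ball, $F_j$ is as close as we wish in $C^1$ to $R_jG_j$, uniformly in $n$. Here $R_j$ rotates the phases of the modes outside $\tau$, so it is an isometry commuting with $G_j$. The same closeness holds for $F_{-j}=F_j^{-1}$, with $R_{-j}=R_j^{-1}$. We take the accuracy high enough that $\|DF_j-R_jD_j\|\le1$ on $U$.

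Let $z,z'\in U$ with $v=z-z'\in\mathcal C_l$ and $l\ne-j$. Then $F_jz-F_jz'$ has a projection of length at least $39|v|$ on $E_j$, and its distance from $E_j$ is at most $2|v|$. In particular,

$$F_jz-F_jz'\in\mathcal C_j,\qquad|F_jz-F_jz'|\ge2|z-z'|. \tag{2.5}$$

*An upper bound.* The maps $F_j$ preserve volume, so the operator

$$\mathsf P\phi=\tfrac14\sum_{j=\pm1,\pm2}\mathbf 1_U\cdot(\mathbf 1_U\phi)\circ F_j$$

is self-adjoint on $L^2(H_{N_n})$.

Take a reduced word $j_1,\dots,j_\ell$, that is, one with $j_{i+1}\ne-j_i$. Consider the points of $U$ whose successive images under $F_{j_1},\dots,F_{j_\ell}$ all lie in $U$. By (2.5), this set meets each line parallel to a fixed vector of $E_{j_1}$ in a set of diameter at most $2^{-\ell}\operatorname{diam}U$. Its volume is therefore at most $C_n2^{-\ell}$, where $C_n$ does not depend on the word.

Let $\ell_k$ be the reduced length of a uniformly random word with $k$ letters. If an orbit stays in $U$ along a word, it also stays in $U$ along the reduced word, since a walk on a tree visits the geodesic between its endpoints. Moreover $\mathbb E\,2^{-\ell_k}\le(7/8)^k$, because $\frac34\cdot\frac12+\frac14\cdot2=\frac78$. Let $\phi\ge0$ be bounded, with $\|\phi\|_{L^2}=1$. The spectral theorem and Jensen's inequality give

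$$(\mathsf P\phi,\phi)^{2k}\le(\mathsf P^{2k}\phi,\phi)\le C_n\|\phi\|_\infty^2\,(7/8)^{2k}.$$

We let $k\to\infty$ with $n$ fixed. The constants depending on $n$ disappear, and

$$(\mathsf P\phi,\phi)\le7/8. \tag{2.6}$$

*A lower bound.* Let $\chi(z)=\chi_0(z_b)\chi_1(\xi/\varepsilon)$ with $\varepsilon<r$. Here $\chi_0,\chi_1$ are continuous with values in $[0,1]$, satisfy $\chi_0(z_*)=\chi_1(0)=1$, and are supported in $\{|z_b-z_*|<r\}$ and $\{|\xi|<1\}$, respectively.

The map $G_j$ fixes every point of $\{\xi=0\}$ and preserves the complement of this set. Hence $\chi$ and $\chi\circ G_j$ both tend to $\chi_0(z_b)\mathbf 1_{\{\xi=0\}}$ as $\varepsilon\to0$. This limit has positive $\nu$-integral, so we can fix $\varepsilon$ with

$$\int|\chi\circ G_j-\chi|\,d\nu<\tfrac1{10}\int\chi\,d\nu,\qquad j=1,2 .$$

This choice does not involve $F_j$. We may thus take the accuracy above so high that, in addition, $|\chi\circ F_j-\chi\circ G_j|<\frac1{20}\int\chi\,d\nu$ on the ball. By (2.4) and weak convergence, for large $n$,

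$$\|(\chi q_n)\circ F_j-\chi q_n\|_{L^1}\le\tfrac15\|\chi q_n\|_{L^1}.$$

By volume preservation the same holds for $j=-1,-2$. The function $\phi=(\chi q_n/\|\chi q_n\|_{L^1})^{1/2}$ is bounded, is supported in $U$, and satisfies $\|\phi\circ F_j-\phi\|^2_{L^2}\le1/5$. Therefore $(\mathsf P\phi,\phi)\ge9/10$, which contradicts (2.6). □

PROPOSITION 2. *Under the assumptions of Lemma 1, $\int\psi\,d\nu=\int\mathsf M_\tau\psi\,d\nu$ for every nondegenerate triad $\tau$ and every $\psi\in C(\mathbb B)$.*

PROOF. Select paths from the events of Proposition 1(ii), and test (2.3) against continuous functions of finitely many modes. The case $\zeta=0$ shows that $\nu$ is invariant under rotations of the phases. The case $\zeta=1$, with target phases zero, shows that it is invariant under the flow of $Y=Y^1_\tau$.

Condition on $J_a$, $J_c$ and the modes outside $\tau$. Almost every conditional measure is invariant under $Y$ and under rotations of the three phases. Let $\pi$ be the conditional law of $x=|z_b|^2$. We must show that $\pi$ is uniform, and we may assume $x_*>0$. Put

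$$Q=\operatorname{Re}(g_\tau\bar z_a\bar z_b\bar z_c),\qquad p(x)=|z_az_bz_c|^2=x(J_a-\beta_ax)(J_c-\beta_cx).$$

Direct computation gives $Yx=2(\lambda_c-\lambda_a)Q$ and $YQ=|g_\tau|^2(\lambda_c-\lambda_a)p'(x)$. The average of $Q^2$ over the phases is $|g_\tau|^2p(x)/2$. Since $Y(Qh(x))$ has integral zero, we obtain

$$\int(ph)'\,d\pi=0\qquad\text{for all }h\in C^\infty([0,x_*]).$$

As $p>0$ on $(0,x_*)$, the measure $\pi$ is a multiple of Lebesgue measure there. As $p$ vanishes at both endpoints, the identity then excludes an atom at any endpoint where $p'\ne0$. Now $p'(0)=J_aJ_c>0$, and $p'(x_*)=0$ only if $z_a=z_c=0$ at $x=x_*$. An atom at such a point is excluded by Lemma 1. □

THEOREM 1. *Assume* (H1)–(H3). *Almost surely, for every nondegenerate triad $\tau$ and every $\psi\in C(\mathbb B)$,*

$$\lim_{T\to\infty}\langle\psi-\mathsf M_\tau\psi\rangle_T=0 .$$

*In particular, let $\nu$ be any limit point of the occupation measures $T^{-1}\int_0^T\delta_{z_t}\,dt$. If $(a,b,c)$ is a triad and $\lambda_b$ lies strictly between $\lambda_a$ and $\lambda_c$, then*

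$$|\lambda_c-\lambda_a|\int|z_c|^2\,d\nu\ \ge\ |\lambda_b-\lambda_a|\int|z_b|^2\,d\nu. \tag{2.7}$$

PROOF. Fix $\tau$, $\psi$ and $\varepsilon>0$. It suffices to show that, for all large $T$,

$$\mathbb P\big(\langle\psi-\mathsf M_\tau\psi\rangle_T>\varepsilon\big)\le(\log T)^{-2}. \tag{2.8}$$

Indeed, the Borel–Cantelli lemma then applies along every geometric sequence of times. Boundedness of $\psi$ controls the intermediate times, and $C(\mathbb B)$ is separable.

Suppose that (2.8) fails along a sequence $T\to\infty$. By Proposition 1(i), it also fails for the Galerkin solution of some order $N=N(T)\to\infty$. We denote this solution by $z_t$ and its density by $f_t$. Let $\mathbf Q$ be $\mathbb P$ conditioned on the event in (2.8), so that $d\mathbf Q/d\mathbb P\le D:=(\log T)^2$. Under $\mathbf Q$, the variable $z_t$ has a density $q_t\le Df_t$.

We show that the densities $\bar q_T=T^{-1}\int_0^Tq_t\,dt$ are asymptotically invariant. Since $\int(\psi-\mathsf M_\tau\psi)\,\bar q_T\ge\varepsilon$, this contradicts Proposition 2.

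For $t\le t'\le T$, put $\Xi=\log\big(f_t(z_t)/f_{t'}(z_{t'})\big)$. Volume preservation gives $\mathbb Ee^{-\Xi}\le1$. Thus $\mathbb E\,\Xi=\operatorname{Ent}(f_{t'})-\operatorname{Ent}(f_t)$ is nonnegative, and $\mathbb E\,\Xi^+\le\mathbb E\,\Xi+1\le CT^{1-\delta}$ by (H3). Gibbs' inequality and the bound $q_t\le Df_t$ yield

$$\operatorname{Ent}(q_{t'})-\operatorname{Ent}(q_t)\le\mathbb E_{\mathbf Q}\Xi+\log D\le CDT^{1-\delta}. \tag{2.9}$$

Fix $t_0>0$. Let $W^t$ be the increment process of $B$ on $[t,t+t_0]$, and let $\mathsf W$ be Wiener measure. Define two relative entropies:

- $K_t$ is that of the $\mathbf Q$-law of $(z_t,W^t)$ with respect to $q_t\otimes\mathsf W$;
- $K_t'$ is that of the $\mathbf Q$-law of $(z_{t+t_0},W^t)$ with respect to $q_{t+t_0}\otimes\mathsf W$.

The bijection $(z,W)\mapsto(\Phi^N_{t_0}(W)z,W)$ preserves the product of Lebesgue measure and $\mathsf W$. Hence

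$$K'_t-K_t=\operatorname{Ent}(q_{t+t_0})-\operatorname{Ent}(q_t).$$

Sum over an arithmetic progression of times with step $t_0$. By the chain rule and convexity of relative entropy, the sum of the $K_t$ is at most the relative entropy of $\mathbf Q$ with respect to $\mathbb P$, which is at most $\log D$. The differences $K'_t-K_t$ telescope and are controlled by (2.9). Integrating over the starting point of the progression gives

$$\frac1T\int_0^{T-t_0}(K_t+K'_t)\,dt\le Ct_0DT^{-\delta}\to0 .$$

By Pinsker's inequality, applied to both laws,

$$\mathbb E\,\|q_{t+t_0}\circ\Phi^N_{t_0}-q_t\|_{L^1}\le\sqrt{2K_t}+\sqrt{2K'_t}\,.$$

Averaging over $t$ proves (2.3), since the ends of the time interval contribute at most $2t_0/T$. This proves (2.8).

Finally, let $\lambda_a<\lambda_b<\lambda_c$. Then $|z_c|^2\ge\beta_c(x_*-x)$ and $|z_a|^2\ge\beta_a(x_*-x)$. The variables $x_*-x$ and $x$ have the same microcanonical mean. This gives (2.7) for both orderings. □

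**3. Applications to the Euler equations.** We consider mean-zero, divergence-free velocity fields on $\mathbb T^d$, $d=2,3$. Each signed mode $a$ has a wave vector $k_a\in\mathbb Z^d\setminus\{0\}$, with $k_{-a}=-k_a$. The triads are the noncollinear triples with $k_a+k_b+k_c=0$. Collinear triples do not interact.

For $d=2$, the $z_a$ are the Fourier coefficients of the vorticity. The Euler equation is $\dot z=X(z)$ with

$$\lambda_a=|k_a|^{-2},\qquad g_\tau=-\det(k_b,k_c).$$

For $d=3$, we use the helical decomposition $u=\sum z_ah_ae^{ik_a\cdot x}$ of [22]. There are two modes for each wave vector, with $|h_a|=1$, $h_{-a}=\bar h_a$ and $ik_a\times h_a=\lambda_ah_a$. Projecting $u\times\operatorname{curl}u$ onto these modes gives $\dot z=X(z)$ with

$$\lambda_a=\pm|k_a|,\qquad g_\tau=-\det(\bar h_a,\bar h_b,\bar h_c).$$

If $n$ is a unit normal to the triad, then $h_a=(n+i\lambda_a^{-1}k_a\times n)/\sqrt2$ up to a phase. Consequently

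$$|g_\tau|=2^{-3/2}\,|k_b\times k_c|\,\frac{|\lambda_a+\lambda_b+\lambda_c|}{|\lambda_a\lambda_b\lambda_c|},$$

which is nonzero by the strict triangle inequality.

Let $|\tau|$ and $\lfloor\tau\rfloor$ be the largest and the smallest wave number in $\tau$. We impose the following conditions.

- The frequencies $\Omega_a$ are arbitrary. They vanish for the Euler equation, and other choices describe the $\beta$-plane or a rotating fluid.
- The noise satisfies (H1), and for some $c>0$ and $\eta\in(0,1]$,
$$\Gamma_\tau\ge c\,\lfloor\tau\rfloor\,|\tau|^{3+\eta}\quad(d=2),\qquad\Gamma_\tau\ge c\,\lfloor\tau\rfloor\,|\tau|^{7+\eta}\quad(d=3). \tag{3.1}$$
- The initial law $\mu$ is that of $(R|k_a|^{-s}\gamma_a)_{a\in\mathcal A}$. Here the $\gamma_a$ are independent standard complex Gaussians, and $R>0$ and $s\ge5$ are arbitrary.

EXAMPLE 1. Give each mode its own Brownian motion, with amplitude $\varepsilon|k_a|^\alpha$. Then $\Gamma_\tau\ge\varepsilon^2|\tau|^{2\alpha}$. The conditions hold for $\alpha>2$ if $d=2$, and for $\alpha>4$ if $d=3$.

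EXAMPLE 2. For the noise (1.2), condition (H1) follows from the Lindemann–Weierstrass theorem. If three complex numbers have sum zero, then the sum of their cubes is three times their product. Hence $|m_\tau|\ge\frac32\varepsilon|k_a||k_b||k_c|$, which gives (3.1).

EXAMPLE 3. Finitely many Brownian motions also suffice for $d=3$. Let $m_a$ consist of the tensor $\varepsilon k_a^{\otimes5}$ and one further coordinate, whose values are independent over $\mathbb Q$. Given a triad, there is a unit vector $e$ with $|e\cdot k|\ge|k|/4$ for its three wave vectors. Pair $m_\tau$ with $e^{\otimes5}$ and use the identity $x^5+y^5+z^5=\frac52xyz(x^2+y^2+z^2)$, valid when $x+y+z=0$. This gives $|m_\tau|\ge c\lfloor\tau\rfloor|\tau|^4$.

LEMMA 2. *Under the above conditions,* (H2) *holds. For every $M>0$,* (H3) *holds for $\mu$ conditioned on $\|z_0\|\le M$.*

PROOF. Implicit constants do not depend on $N$ or $T$. Put $\rho=1$ for $d=2$ and $\rho=5/2$ for $d=3$. In two dimensions $|g_\tau|\le\lfloor\tau\rfloor|\tau|$, and in three dimensions $|g_\tau|\le1$. In both cases,

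$$c_\tau\lesssim|\tau|^\rho\lfloor\tau\rfloor^{-d/2},\qquad\Gamma_\tau\gtrsim\lfloor\tau\rfloor\,|\tau|^{2\rho+d-1+\eta}. \tag{3.2}$$

Fix the shortest wave vector of a triad and apply the Cauchy–Schwarz inequality to the other two, then apply it to the sum over the shortest one. For $\Lambda\ge1$ and any ordering of the modes in each triad, this gives

$$\sum_{|\tau|\le\Lambda}\lfloor\tau\rfloor^{-d/2}|x_a||y_b||z_c|\lesssim\log(2\Lambda)\,\|x\|\|y\|\|z\|. \tag{3.3}$$

With $\varrho_\tau=|\tau|^{1/10}$, the coefficient in (H2) is $\lesssim|\tau|^{-1/10}\lfloor\tau\rfloor^{-d/2}$. So (H2) follows from (3.3) by summation over dyadic $\Lambda$.

*Weighted energies.* Let $w>0$ be continuous and piecewise smooth on $[1,\infty)$, with

$$\rho+d+\eta\le xw'(x)/w(x)\le C_0. \tag{3.4}$$

Put $\mathcal H_w(z)=\sum_aw(|k_a|)|z_a|^2$, $\kappa=d+\eta/2$ and $\tilde w(x)=x^{-\kappa}w(x)$. We claim that the Galerkin solutions satisfy

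$$|\mathbb E\mathcal H_w(z_t)-\mathbb E\mathcal H_w(z_0)|\lesssim\mathbb E\mathcal H_{\tilde w}(z_0)+\mathbb E\mathcal H_{\tilde w}(z_t)+\int_0^t\mathbb E\mathcal H_{\tilde w}(z_r)\,dr. \tag{3.5}$$

The constant may depend on $M$, and depends on $w$ only through $C_0$.

Writing $w_a=w(|k_a|)$, we have $X\mathcal H_w=\sum_\tau\operatorname{Re}(\varphi_\tau\bar z_a\bar z_b\bar z_c)$ with

$$\varphi_\tau=2g_\tau\big((w_a-w_b)(\lambda_b-\lambda_c)+(w_c-w_b)(\lambda_a-\lambda_b)\big).$$

For $d=3$, clearly $|\varphi_\tau|\lesssim w(|\tau|)|\tau|$. For $d=2$, let $k_a$ be the shortest vector. Then

$$|\lambda_b-\lambda_c|\lesssim\lfloor\tau\rfloor|\tau|^{-3},\qquad|w_c-w_b|\lesssim w(|\tau|)\lfloor\tau\rfloor/|\tau|,\qquad|\lambda_a-\lambda_b|\le\lfloor\tau\rfloor^{-2},$$

so that $|\varphi_\tau|\lesssim w(|\tau|)$. In both dimensions, $|\varphi_\tau|\lesssim w(|\tau|)|\tau|^{\rho-1}\lfloor\tau\rfloor^{1-d/2}$.

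The generator of the Galerkin system is $\mathcal L_0+X$. The operator $\mathcal L_0$ annihilates $\mathcal H_w$ and multiplies $\bar z_a\bar z_b\bar z_c$ by $-(i\Omega_\tau+\Gamma_\tau/2)$. Define

$$\mathcal G=\sum_\tau\operatorname{Re}\frac{\varphi_\tau\,\bar z_a\bar z_b\bar z_c}{i\Omega_\tau+\Gamma_\tau/2},\qquad\text{so that}\qquad(\mathcal L_0+X)(\mathcal H_w+\mathcal G)=X\mathcal G .$$

By (3.2), the coefficients of $\mathcal G$ are $\lesssim w(|\tau|)|\tau|^{-\rho-d-\eta}\lfloor\tau\rfloor^{-d/2}$. Two wave numbers of every triad are comparable to $|\tau|$. Hence (3.3) and $\|z\|\le M$ give $|\mathcal G|\lesssim\mathcal H_{\tilde w}$.

A term of $X\mathcal G$ comes from two triads $\tau,\tau'$ sharing a mode, and is quartic in their other modes. With suitable signs, the four wave vectors of these modes sum to zero. If the largest has dyadic size $\Lambda$, then two of them are comparable to $\Lambda$, and $|\tau|,|\tau'|\lesssim\Lambda$. By (3.2) and (3.4), the coefficient of the term is

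$$\lesssim w(\Lambda)\Lambda^{-d-\eta}\lfloor\tau\rfloor^{-d/2}\lfloor\tau'\rfloor^{-d/2}.$$

Apply the Cauchy–Schwarz inequality in the shared mode, and then the dual form of (3.3) to each triad. We obtain

$$|X\mathcal G|\lesssim\sum_{\Lambda\ \mathrm{dyadic}}w(\Lambda)\Lambda^{-d-\eta}\log^2(2\Lambda)\,M^2\sum_{|k_a|\asymp\Lambda}|z_a|^2\lesssim\mathcal H_{\tilde w}.$$

Dynkin's formula now proves (3.5).

*The entropy.* For large $T$, put

$$K=T^{1/\kappa},\qquad L=T^{1/(d+\eta/4)},\qquad w(x)=x^{2s}\min(1,x/L)^J .$$

Since $L/K$ is a positive power of $T$, we can fix $J>\kappa$, independent of $T$, such that $Tw(K)\le L^{d-\kappa}$. Both $w$ and $\tilde w$ satisfy (3.4), because $s\ge5$.

Apply (3.5) to $\tilde w$. Splitting the sum at wave number $K$ shows that the functional on its right-hand side is at most $T^{-1}\mathcal H_{\tilde w}+M^2w(K)$. Initially,

$$\mathbb E\mathcal H_{\tilde w}(z_0)\lesssim\sum_k|k|^{-\kappa}\min(1,|k|/L)^J\lesssim L^{d-\kappa}.$$

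Gronwall's lemma gives $\sup_{t\le T}\mathbb E\mathcal H_{\tilde w}(z_t)\lesssim L^{d-\kappa}$. Applying (3.5) to $w$, we conclude that

$$\mathbb E\mathcal H_w(z_T)-\mathbb E\mathcal H_w(z_0)\lesssim TL^{d-\kappa}. \tag{3.6}$$

Compare $f^N_T$ with the Gaussian density with variances $R^2/w_a$. Gibbs' inequality gives

$$\operatorname{Ent}(f_T^N)\le\sum_{a\in\mathcal A_N}\log(\pi R^2/w_a)+R^{-2}\,\mathbb E\mathcal H_w(z_T).$$

The density $f^N_0$ is at most $\mu(\mathbb B)^{-1}$ times the Gaussian marginal density, and $w(x)\le x^{2s}$. Therefore

$$\operatorname{Ent}(f_0^N)\ge\log\mu(\mathbb B)+\sum_{a\in\mathcal A_N}\log(\pi R^2|k_a|^{-2s})+R^{-2}\,\mathbb E\mathcal H_w(z_0).$$

Subtracting and using (3.6), we find

$$\operatorname{Ent}(f_T^N)-\operatorname{Ent}(f_0^N)\lesssim1+\sum_{0<|k|\le L}\log\frac L{|k|}+TL^{d-\kappa}\lesssim L^d+TL^{d-\kappa}.$$

Both terms are powers of $T$ with exponent less than one. This is (H3). □

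THEOREM 2. *Under the above conditions, the following holds almost surely, for $\mu$-almost every initial condition.*

(i) *If $d=2$, the solution condenses. Energy and enstrophy are conserved, and*

$$\lim_{T\to\infty}\frac1T\int_0^T\|u_t-\Pi u_t\|^2_{L^2}\,dt=0 .$$

(ii) *If $d=3$, the energy is conserved, and for every $n$,*

$$\lim_{T\to\infty}\frac1T\int_0^T\sum_{|k|\le n}|\hat u_t(k)|^2\,dt=0 .$$

PROOF. The conservation laws pass to the limit from the Galerkin systems. By Lemma 2, Theorem 1 applies on $\{\|z_0\|\le M\}$ for every integer $M$. By Fubini's theorem, its conclusion holds almost surely for $\mu$-almost every $z_0$. Let $\nu$ be any limit point of the occupation measures.

Take a mode with wave vector $k$. Choose a unit lattice vector $e$, not parallel to $k$, with $e\cdot k\ge0$, and put $k_j=k+je$. The lengths $|k_j|$ increase strictly, and the vectors $e,k_j,-k_{j+1}$ are noncollinear with sum zero. Let $n_j$ be the $\nu$-integral of $|z_b|^2$ for the mode $b$ with wave vector $k_j$. For $d=3$, we take $b$ with the same sign of $\lambda$ as the given mode. We have $\sum_jn_j\le M^2$.

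(i) Let $|k|>1$. Then $1>|k_j|^{-2}>|k_{j+1}|^{-2}$, so (2.7) shows that $(1-|k_j|^{-2})\,n_j$ is nondecreasing in $j$. This sequence tends to zero, hence $n_0=0$. As $\nu$ was arbitrary, $\langle|\omega_k|^2\rangle_T\to0$ for every $|k|>1$. The energy of the modes $|k|>n$ is at most $\mathcal Z/n^2$ at all times, and (i) follows.

(ii) Use the mode with wave vector $e$ whose $\lambda$ has the opposite sign. Then (2.7) shows that $(|k_j|+1)\,n_j$ is nondecreasing. If $n_0>0$, then $n_j\ge c/(j+1)$ for some $c>0$, which is not summable. So $n_0=0$ for every mode. □

COROLLARY 1. *In the situation of Theorem 2 there is a set of times of density one along which, for every $r>0$, we have $\|\omega_t\|_{H^r}\to\infty$ if $d=2$ and $\|u_t\|_{H^r}\to\infty$ if $d=3$.*

PROOF. A bounded nonnegative function whose time averages tend to zero converges to zero along a set of times of density one. Apply this to $\|u_t-\Pi u_t\|^2_{L^2}$ for $d=2$, and to $\|u_t\|^2_{H^{-1}}$ for $d=3$. Along the resulting set, and for every $n\ge1$, the modes $|k|>n$ carry in the limit the enstrophy $\mathcal Z-\mathcal E$ if $d=2$, and all the energy if $d=3$. Both quantities are positive $\mu$-almost surely. □

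REMARK 3. The proofs remain valid for the three-dimensional equation restricted to the modes with $\lambda_a>0$. Now (2.7) makes $(|k_j|-1)\,n_j$ nondecreasing, and the helicity $\sum|k_a||z_a|^2$ controls the energy at high wave numbers. The solution therefore condenses. An inverse cascade under this restriction was observed numerically in [5].

REMARK 4. Growth of $m_a$ is needed only to offset the unboundedness of the Euler nonlinearity. Suppose that each $g_\tau$ is multiplied by a nonzero factor that decays faster than every power of $|\tau|$, so that the drift is smoothing, as in [2]. Then (H2) holds for any noise, and (3.5) holds with $\mathcal G=0$. In this case Theorem 2 requires only (H1), which is satisfied by a single Brownian motion with arbitrarily small, rapidly decreasing, rationally independent coefficients.

## REFERENCES

[1] AGAZZI, A., MATTINGLY, J. C. and MELIKECHI, O. (2023). Random splitting of fluid models: Unique ergodicity and convergence. *Comm. Math. Phys.* **401** 497–549.

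[2] BAUDOIN, F. and TEICHMANN, J. (2005). Hypoellipticity in infinite dimensions and an application in interest rate theory. *Ann. Appl. Probab.* **15** 1765–1777.

[3] BEDROSSIAN, J., BLUMENTHAL, A. and PUNSHON-SMITH, S. (2022). A regularity method for lower bounds on the Lyapunov exponent for stochastic differential equations. *Invent. Math.* **227** 429–516.

[4] BEDROSSIAN, J., COTI ZELATI, M., PUNSHON-SMITH, S. and WEBER, F. (2020). Sufficient conditions for dual cascade flux laws in the stochastic 2d Navier–Stokes equations. *Arch. Ration. Mech. Anal.* **237** 103–145.

[5] BIFERALE, L., MUSACCHIO, S. and TOSCHI, F. (2012). Inverse energy cascade in three-dimensional isotropic turbulence. *Phys. Rev. Lett.* **108** 164501.

[6] CATELLIER, R. and GUBINELLI, M. (2016). Averaging along irregular curves and regularisation of ODEs. *Stochastic Process. Appl.* **126** 2323–2366.

[7] CHOUK, K., GUBINELLI, M., LI, G., LI, J. and OH, T. Nonlinear PDEs with modulated dispersion II: Korteweg–de Vries equation. arXiv:1406.7675.

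[8] FRIZ, P. K. and HAIRER, M. (2020). *A Course on Rough Paths*, 2nd ed. Springer, Cham.

[9] FURSTENBERG, H. (1963). Noncommuting random products. *Trans. Amer. Math. Soc.* **108** 377–428.

[10] GERASIMOVIČS, A. and HAIRER, M. (2019). Hörmander's theorem for semilinear SPDEs. *Electron. J. Probab.* **24**. arXiv:1811.06339.

[11] HAIRER, M. and MATTINGLY, J. C. (2006). Ergodicity of the 2D Navier–Stokes equations with degenerate stochastic forcing. *Ann. of Math.* **164** 993–1032.

[12] HAIRER, M. and MATTINGLY, J. C. (2011). A theory of hypoellipticity and unique ergodicity for semilinear stochastic PDEs. *Electron. J. Probab.* **16** 658–738.

[13] KAIMANOVICH, V. A. and VERSHIK, A. M. (1983). Random walks on discrete groups: Boundary and entropy. *Ann. Probab.* **11** 457–490.

[14] KESTEN, H. (1959). Symmetric random walks on groups. *Trans. Amer. Math. Soc.* **92** 336–354.

[15] KRAICHNAN, R. H. (1967). Inertial ranges in two-dimensional turbulence. *Phys. Fluids* **10** 1417–1423.

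[16] KRAICHNAN, R. H. (1973). Helical turbulence and absolute equilibrium. *J. Fluid Mech.* **59** 745–752.

[17] NERSESYAN, V. (2009). Growth of Sobolev norms and controllability of the Schrödinger equation. *Comm. Math. Phys.* **290** 371–387.

[18] OLLA, S., VARADHAN, S. R. S. and YAU, H.-T. (1993). Hydrodynamical limit for a Hamiltonian system with weak noise. *Comm. Math. Phys.* **155** 523–560.

[19] STAFFILANI, G. and TRAN, M.-B. (2021). On the wave turbulence theory for a stochastic KdV type equation. arXiv:2106.09819.

[20] SZNITMAN, A.-S. and WIDMAYER, K. (2026). Inviscid limit and an effective energy-enstrophy diffusion process. Preprint.

[21] TZVETKOV, N. (2015). Quasiinvariant Gaussian measures for one-dimensional Hamiltonian partial differential equations. *Forum Math. Sigma* **3** e28.

[22] WALEFFE, F. (1992). The nature of triad interactions in homogeneous turbulence. *Phys. Fluids A* **4** 350–363.
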